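\documentclass[12pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}

\newcommand{\rd}{{\rm d}}
\newcommand{\re}{{\rm e}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\PP}{{\mathsf P}}
\newcommand{\EE}{{\mathsf E}}
\newcommand{\calD}{{\mathcal D}}
\newcommand{\calG}{{\mathcal G}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calQ}{{\mathcal Q}}
\newcommand{\calU}{{\mathcal U}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem*{corollary}{Corollary}

\begin{document}

\title{On Generic Unsolvability of the Asymptotic Plateau Problem
in All Dimensions and Codimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The asymptotic Plateau problem asks for a minimal submanifold of a
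Cartan--Hadamard manifold with a prescribed boundary at infinity.
Anderson solved it in hyperbolic space in 1982. Its extensions to
manifolds with sectional curvature $K\le-1$ rely on an additional
hypothesis, such as a lower curvature bound or convexity at infinity.
We prove that without such a hypothesis the problem can fail for
\emph{all} boundary data at once, even if the solution is not required
to minimize area, and that this behavior is typical. Namely, for a
Baire generic Cartan--Hadamard metric with $K\le-1$ in any dimension
$n\ge3$, every nonzero stationary varifold of any dimension
$2\le k\le n-1$ accumulates at every point of the sphere at infinity.
So does every connected, noncompact, properly immersed submanifold of
these dimensions with bounded mean curvature. For the same metrics we
obtain a one-point Liouville theorem: an entire minimal graph, or a
$p$-harmonic function of polynomial growth, is constant as soon as it
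has a limit at a single point at infinity. The proofs use an explicit
barrier on a warped hyperbolic space, which can be attached to any
given geodesic ball and aimed at any given open set of directions.
\end{abstract}

\section{Introduction}\label{sec1}

A \emph{Cartan--Hadamard manifold} is a complete, simply connected
Riemannian manifold $M$ with sectional curvature $K\le0$. It is
compactified by its sphere at infinity $\partial_\infty M$, and we
write $\partial_\infty\Sigma$ for the set of points of this sphere at
which a subset $\Sigma\subset M$ accumulates. Let $n=\dim M$, and let
$\Gamma\subset\partial_\infty M$ be a closed submanifold of dimension
$k-1$, where $2\le k\le n-1$. The \emph{asymptotic Plateau problem} is
to find a $k$-dimensional minimal submanifold $\Sigma$, proper and
without boundary in $M$, such that
\begin{equation}\label{eq:plateau}
\partial_\infty\Sigma=\Gamma.
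\end{equation}
One usually allows singularities and looks for an area-minimizing
current. The natural curvature assumption\footnote{The problem is
formulated under this assumption, for example, in Ref.\
\cite[Problem~4.1]{Br}. For a survey of the subject, see Ref.\
\cite{Cos}.} is
\begin{equation}\label{eq:K}
K\le-1.
\end{equation}
It suffices in the analogous case $k=1$, since it ensures that any two
points at infinity are joined by a geodesic.

The theory began with the work of Anderson \cite{And1}, who solved the
problem in the hyperbolic space $\HH^n$. Bangert and Lang \cite{BL}
treated metrics that are bi-Lipschitz equivalent to one of pinched
negative curvature, and Lang \cite{Lang} treated Gromov hyperbolic
manifolds of bounded geometry. Some manifolds of unbounded curvature
were covered by Ripoll and Tomi \cite{RTo} in the case of minimal
discs. Casteras, Holopainen, and Ripoll \cite{CHR1} then solved the
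problem, for all $k$ and for currents modulo~$2$, whenever $M$ is
\emph{strictly convex at infinity}. Roughly speaking, this means that
each point at infinity has arbitrarily small neighborhoods with convex
complement. By a result of Ripoll and Telichevesky \cite{RT}, it holds
if Eq.~(\ref{eq:K}) is supplemented by the bound
$K\ge-\re^{2r}r^{-2-\varepsilon}$ for large $r$, where $r$ is the
distance from a fixed point and $\varepsilon>0$. Hypersurfaces of
prescribed mean curvature were studied under the same convexity
condition in Ref.\ \cite{CHR2}, and asymptotically locally hyperbolic
manifolds were recently considered by Wood \cite{Wood}.

There is a parallel history for the \emph{Dirichlet} problem at
infinity. For the Laplace equation in pinched negative curvature it was
solved by Anderson \cite{And2} and Sullivan \cite{Sul}. Here it is known
that Eq.~(\ref{eq:K}) alone is not enough: three-dimensional
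counterexamples were found by Ancona \cite{Anc} and Borb\'ely
\cite{Bor}. Holopainen and Ripoll \cite{HR} extended Borb\'ely's example
to a class of quasilinear equations including the minimal graph
equation. Their graphs lie in the product $M\times\RR$, which contains
flat planes, so this result does not decide the Plateau problem under
condition (\ref{eq:K}).

In the present paper, we show that under condition (\ref{eq:K}) the
problem (\ref{eq:plateau}) typically has no solution for any $k$ and any
$\Gamma$. To make this precise, put $r=|x|$ for $x\in\RR^n$, let $S$ be
the unit sphere, and let $B_R:=\{r\le R\}$. Denote by $\calG$ the set of
smooth metrics $g$ on $\RR^n$ that satisfy Eq.~(\ref{eq:K}) and have the
polar form
\begin{equation}\label{eq:polar}
g=\rd r^2+g_r,
\end{equation}
where $g_r$ are metrics on $S$. Such metrics are complete, and every
$n$-dimensional Cartan--Hadamard manifold with $K\le-1$ is represented
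in $\calG$ by means of normal coordinates. For each $g\in\calG$ the
sphere at infinity is identified with $S$: we have $x\to\xi\in S$ if and
only if $|x|\to\infty$ and $x/|x|\to\xi$.

We give $\calG$ the topology of $C^\infty$ convergence on compact sets.
By Rauch's theorem each $g\in\calG$ dominates the Euclidean metric.
Hence $\calG$ is a closed subset of the Fr\'echet space of smooth
symmetric tensor fields, and Baire's theorem applies to it.

Our main result is as follows.

\begin{theorem}\label{th1}
For every $n\ge3$ there is a dense $G_\delta$ set $\calG_*\subset\calG$
with the following property. Let $g\in\calG_*$ and $2\le k\le n-1$, and
let $\Sigma\subset(\RR^n,g)$ be either
\begin{itemize}
\item[\rm(i)] the support of a nonzero stationary $k$-varifold, or
\item[\rm(ii)] a connected, noncompact, properly immersed
$k$-dimensional submanifold with bounded mean curvature and compact
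(possibly empty) boundary.
\end{itemize}
Then $\partial_\infty\Sigma=S$. In particular, the problem
(\ref{eq:plateau}) has no solution for any nonempty closed set
$\Gamma\ne S$.
\end{theorem}

Case (i) includes area-minimizing currents without boundary, with
integer coefficients or modulo~$2$. It also includes all properly
immersed minimal submanifolds without boundary, whatever their topology
or Morse index. Case (ii) shows that it does not help to prescribe a
bounded mean curvature, or to ask only for a solution near infinity.

The idea of the proof is that a submanifold of dimension at least two
can be steered by a feature of the metric that radial geodesics do not
see. Consider a metric of revolution whose orbits have radius $h$. A
function $V$ that is constant on the orbits has a Hessian eigenvalue
$\langle\nabla V,\nabla\ln h\rangle$ of multiplicity $n-2$, and every
$2$-plane tangent to a level set of $V$ contains a direction tangent to
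an orbit. If $h$ grows very fast, the level sets of any such $V$ that
increases along $\nabla h$ are therefore barriers for minimal
submanifolds of all dimensions $k\ge2$. We choose $h$ so that these
barriers force a minimal submanifold leaving a given ball to reach a
given hemisphere of directions. This hemisphere does not depend on the
size of the ball. We can therefore first change the round metric on $S$
so that the hemisphere lies in any prescribed open set, and Baire's
theorem then handles all open sets together.

The use of a rapidly growing warping function over the hyperbolic plane
is due to Ancona \cite{Anc} and Borb\'ely \cite{Bor}; our model has the
same general form as Borb\'ely's. Its effect on Brownian motion was
analyzed by Arnaudon, Thalmaier, and Ulsamer \cite{ATU}. What we add is
a barrier that works in every codimension, and a way of aiming it at an
arbitrary open set from an arbitrary ball.

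The same barrier controls solutions of the equations
\begin{equation}\label{eq:Q}
\calQ u:=\dv\left(a(|\nabla u|)\,\frac{\nabla u}{|\nabla u|}\right)=0,
\end{equation}
where $a\in C[0,\infty)\cap C^1(0,\infty)$, $a(0)=0$, and
\begin{equation}\label{eq:a}
0<z\,a'(z)\le L\,a(z)\qquad(z>0)
\end{equation}
for some constant $L\ge1$. The main examples are the $p$-Laplace
equation, $a(z)=z^{p-1}$ with $1<p<\infty$, and the minimal graph
equation, $a(z)=z/\sqrt{1+z^2}$.

\begin{theorem}\label{th2}
Let $g\in\calG_*$, and let $u\colon\RR^n\to\RR$ be either
\begin{itemize}
\item[\rm(i)] a locally Lipschitz weak subsolution of an equation
(\ref{eq:Q}), such that $u\le C(1+r)^N$ for some $C$ and $N$, or
\item[\rm(ii)] a $C^2$ subsolution of the minimal graph equation, with
no restriction on its growth.
\end{itemize}
Then
\begin{equation}\label{eq:limsup}
\limsup_{x\to\xi}u(x)=\sup_{\RR^n}u\qquad\text{for every }\xi\in S.
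\end{equation}
Consequently, a solution of Eq.~(\ref{eq:Q}) of polynomial growth, or an
arbitrary entire solution of the minimal graph equation, is constant if
it has a limit at one point of $S$.
\end{theorem}

For comparison, the result of Ref.\ \cite{HR} concerns $n=3$ and
excludes nonconstant solutions that are continuous on the whole sphere
at infinity. We do not claim that all bounded solutions are constant,
and we do not decide whether minimal submanifolds with
$\partial_\infty\Sigma=S$ exist for $g\in\calG_*$.

The construction also shows that a phenomenon discovered by Ancona
\cite{Anc} in dimension three is generic in every dimension $n\ge3$.

\begin{corollary}
If $g\in\calG_*$ then, almost surely, Brownian motion on $(\RR^n,g)$
accumulates at every point of $S$.
\end{corollary}

The paper is organized as follows. Section \ref{sec2} describes the
model space. In Section \ref{sec3} we show how to join an arbitrary ball
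to a hyperbolic end. In Section \ref{sec4} we define the barriers and
prove that the metrics admitting them form an open dense set. Theorems
\ref{th1} and \ref{th2} and the Corollary are proved in
Section~\ref{sec5}.

\section{Warped hyperbolic space}\label{sec2}

Fix a smooth convex function $G_0$ on $\RR$ that vanishes on
$(-\infty,0]$ and is positive on $(0,\infty)$. For $\lambda>0$ set
$G_\lambda(z):=\re^{\lambda z}G_0(z)$. Since $G_0'\ge0$ and $G_0''\ge0$,
we have
\begin{equation}\label{eq:G}
G_\lambda'\ge\lambda G_\lambda\ge0,\qquad
G_\lambda''\ge\lambda G_\lambda'.
\end{equation}
We shall use the Hessian comparison theorem (see, e.g., Ref.\
\cite{Pet}) in the following form: if a metric (\ref{eq:polar}) has
$K\le-1$ on $B_R$, then
\begin{equation}\label{eq:comp}
\Hess r\ge\coth r\,(g-\rd r^2)\qquad(0<r\le R).
\end{equation}

Choose an oriented geodesic in $\HH^n$, the \emph{axis}, and a point $o$
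on it. In Fermi coordinates the hyperbolic metric is
\[
\rd t^2+\cosh^2 t\,\rd s^2+\sinh^2 t\,\rd\omega^2.
\]
Here $t\ge0$ is the distance from the axis, $s\in\RR$ is arc length
along the axis measured from $o$, and $\rd\omega^2$ is the metric of the
unit sphere $S^{n-2}$. The distance $\rho$ from $o$ satisfies
\begin{equation}\label{eq:rho}
\cosh\rho=\cosh t\cosh s,\qquad t\le\rho\le t+|s|.
\end{equation}
We call the half-plane of the variables $(t,s)$, with the metric
$g_B=\rd t^2+\cosh^2t\,\rd s^2$, the \emph{base}, and the spheres
$S^{n-2}$ the \emph{fibers}. In the orthonormal frame $e_1=\partial_t$,
$e_2=\partial_s/\cosh t$, the Hessian of a function $f$ on the base is
\begin{equation}\label{eq:HessB}
\Hess_B f=
\begin{pmatrix}
f_{tt}&\dfrac{f_{ts}-f_s\tanh t}{\cosh t}\\[.8pc]
\dfrac{f_{ts}-f_s\tanh t}{\cosh t}&\dfrac{f_{ss}}{\cosh^2t}+f_t\tanh t
\end{pmatrix}.
\end{equation}

Given $t_0>0$, set
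\begin{equation}\label{eq:phi}
\beta(t):=\tanh t-\tanh t_0,\qquad
\varphi(t,s):=\re^{-s}\beta(t),
\end{equation}
and define a new metric on $\HH^n$ by
\begin{equation}\label{eq:model}
g^\lambda:=g_B+h^2\,\rd\omega^2,\qquad h:=\sinh t+G_\lambda(\varphi).
\end{equation}
It coincides with the hyperbolic metric on the tube $\{t\le t_0\}$, so it
is smooth. Only the size of the fibers has been changed. Hence
$g^\lambda$ still has polar form in the hyperbolic polar coordinates
about $o$, with the same radial function $\rho$.

For a function $f=f(t,s)$, the gradient with respect to $g^\lambda$ is
the gradient on the base. For $t>0$ its Hessian is block diagonal. One
block is $\Hess_Bf$, and the other is the scalar
\begin{equation}\label{eq:mu}
\mu_\lambda(f):=\frac{\langle\nabla f,\nabla h\rangle}{h}
=\frac{f_t\cosh t+G_\lambda'(\varphi)\,
\langle\nabla f,\nabla\varphi\rangle}{\sinh t+G_\lambda(\varphi)}
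\end{equation}
acting on the $(n-2)$-dimensional tangent space of the fiber.

\begin{proposition}\label{pr:curv}
Given $t_0>0$ and $\rho_*>0$, the metric $g^\lambda$ has $K\le-1$ on
$\{\rho\le\rho_*\}$ for all sufficiently large $\lambda$.
\end{proposition}

\begin{proof}
By the formulas of Bishop and O'Neill \cite{BO}, each sectional
curvature of the warped product (\ref{eq:model}) is a convex combination
of the curvature $-1$ of the base, the eigenvalues of
$-h^{-1}\Hess_Bh$, and (if $n\ge4$) the number $(1-|\nabla h|^2)/h^2$.
It therefore suffices to check that
\begin{equation}\label{eq:h}
\Hess_Bh\ge h\,g_B,\qquad|\nabla h|^2\ge1+h^2
\end{equation}
on the compact set $E:=\{t\ge t_0,\ \rho\le\rho_*\}$. The function
$\sinh t$ satisfies both relations with equality.

We have $\varphi_t=\re^{-s}/\cosh^2t>0$, and the kernel of $\rd\varphi$
in the base is spanned by $T=\beta\cosh t\;e_1+e_2$. By
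Eq.~(\ref{eq:HessB}),
\begin{align*}
\re^{s}\Hess_B\varphi\,(T,T)
&=-2\beta^2\tanh t+2\beta\left(\beta\tanh t-\frac{1}{\cosh^2t}\right)
+\frac{\beta+\tanh t}{\cosh^2t}\\
&=\frac{\tanh t_0}{\cosh^2t}>0.
\end{align*}
Thus $\Hess_B\varphi$ is positive on $\ker\rd\varphi$. By compactness
there is $c_1>0$ such that
$\Hess_B\varphi+\lambda\,\rd\varphi^2\ge c_1g_B$ on $E$ for all large
$\lambda$. Write $G=G_\lambda(\varphi)$ and $G'=G_\lambda'(\varphi)$.
Using Eq.~(\ref{eq:G}), we obtain on $E$, for large $\lambda$,
\begin{gather*}
\Hess_BG\ge G'\,(\Hess_B\varphi+\lambda\,\rd\varphi^2)
\ge\lambda c_1G\,g_B\ge G\,g_B,\\
\partial_tG=G'\varphi_t\ge\lambda\varphi_t\,G\ge G.
\end{gather*}
The first line gives the first inequality in Eq.~(\ref{eq:h}). The
second line gives $|\nabla h|^2\ge(\cosh t+G)^2\ge1+(\sinh t+G)^2$.
\end{proof}

We next construct a function that increases along $\nabla\varphi$ and
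yet tends to $-\infty$ throughout the half-space $\{s\ge0\}$. Put
\[
t_1:=t_0+1,\qquad c:=\tfrac12\,\beta(t_1)\in(0,1).
\]
Choose a smooth function $q$ on $[0,\infty)$ such that $q(t)=t^2$ for
$t\le t_1$, \,$q'\ge-c$ everywhere, and $q'(t)=-c$ for large $t$. Then
\begin{equation}\label{eq:w}
w:=q(t)-s
\end{equation}
is a smooth function on $\HH^n$. For some constant $C_0$ we have
$q(t)\le C_0-ct$, so Eq.~(\ref{eq:rho}) gives
\begin{equation}\label{eq:wdecay}
w\le C_0-c\rho\qquad\text{on }\{s\ge0\}.
\end{equation}

\begin{proposition}\label{pr:w}
{\rm(a)} On $\{t\ge t_0\}$ we have
$\langle\nabla w,\nabla\varphi\rangle>0$ and
$\langle\nabla\rho,\nabla\varphi\rangle>0$.

{\rm(b)} Put $m:=\max\{1,t\}$ and fix $\rho_*>0$. If $\lambda$ is large
enough then, on the set $\{t\le t_1,\ \rho\le\rho_*\}$ and with respect
to $g^\lambda$,
\begin{equation}\label{eq:tube}
|\nabla w|\le3m,\qquad\Hess w\ge0,\qquad\tr_P\Hess w\ge m
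\end{equation}
for every tangent $2$-plane $P$, where $\tr_P$ denotes the trace of the
restriction to~$P$.
\end{proposition}

\begin{proof}
(a) A direct computation gives
\[
\langle\nabla w,\nabla\varphi\rangle
=\frac{\re^{-s}(q'+\beta)}{\cosh^2t},\qquad
\langle\nabla\cosh\rho,\nabla\varphi\rangle
=\frac{\re^{-s}(\tanh t\cosh s-\beta\sinh s)}{\cosh t}.
\]
For $t_0\le t\le t_1$ we have $q'>0$ and $\beta\ge0$, while for
$t\ge t_1$ we have $q'+\beta\ge-c+2c>0$. The second expression is
positive because $0\le\beta<\tanh t$.

(b) By continuity we may assume that $t>0$. Here $w=t^2-s$, so
$|\nabla w|^2\le4t^2+1\le9m^2$, and
\[
\Hess_Bw=\begin{pmatrix}2&\tanh t/\cosh t\\
\tanh t/\cosh t&2t\tanh t\end{pmatrix}.
\]
This matrix is nonnegative, and its larger eigenvalue is at least
$\max\{2,\,2t\tanh t\}\ge m$. For $t\le t_0$ the fiber eigenvalue is
$\mu_\lambda(w)=2t\coth t\ge m$. For $t_0\le t\le t_1$, Eqs.\
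(\ref{eq:G}) and (\ref{eq:mu}) yield
\[
\mu_\lambda(w)\ge\min\bigl\{2t\coth t,\
\lambda\langle\nabla w,\nabla\varphi\rangle\bigr\},
\]
which is at least $m$ for large $\lambda$, by part (a) and compactness.
So all eigenvalues of $\Hess w$ are nonnegative, and at most one of them
is less than $m$. The trace over a $2$-plane is at least the sum of the
two smallest eigenvalues, and Eq.~(\ref{eq:tube}) follows.
\end{proof}

\section{Extension of metrics}\label{sec3}

It is well known that a negatively curved metric can be continued past a
convex boundary by a sufficiently fast warping (for results of this
kind, see Ref.\ \cite{PV}). We need a version that keeps the exact bound
(\ref{eq:K}) and ends with a prescribed round metric on $S$, so we give
a proof.

\begin{proposition}\label{pr:ext}
Let $g$ be a smooth metric on $\RR^n$ of the form (\ref{eq:polar}), with
$K\le-1$ in a neighborhood of $B_R$. Let $\gamma$ be any metric of
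constant curvature $1$ on $S$, and let $\kappa_0\ge1$. Then there is
$\tilde g\in\calG$ such that $\tilde g=g$ on $B_R$ and
\begin{equation}\label{eq:end}
\tilde g=\rd r^2+\kappa^{-2}\sinh^2\bigl(\kappa(r-r_0)\bigr)\,\gamma
\qquad(r\ge R_1),
\end{equation}
for some constants $\kappa\ge\kappa_0$, $r_0\in\RR$, and
$R_1>\max\{R,r_0\}$.
\end{proposition}

\begin{proof}
Choose $\delta>0$ so that $K\le-1$ on $B_{R+\delta}$. Let $\gamma_r$ be
a smooth family of metrics on $S$ with $\gamma_r=g_r$ for
$r\le R+\delta$ and $\gamma_r=\gamma$ for $r\ge R+2\delta$. On the shell
$R\le r\le R+3\delta$ we compare the metrics
\[
\bar g:=\rd r^2+\gamma_r,\qquad
\tilde g:=\rd r^2+\re^{2f(r)}\gamma_r,\qquad f(r):=G_\lambda(r-R).
\]
If $W=\frac12\gamma_r^{-1}\partial_r\gamma_r$ is the shape operator of
the spheres for $\bar g$, then their shape operator for $\tilde g$ is
$W+f'I$.

Let $X,Y$ be $\gamma_r$-orthonormal vectors tangent to $S$, and put
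$\tilde X=\re^{-f}X$, $\tilde Y=\re^{-f}Y$, and
$W_X=\gamma_r(WX,X)$. The Riccati, Gauss, and Codazzi equations give,
respectively,
\begin{align*}
\tilde K(\partial_r,Y)&=\bar K(\partial_r,Y)-f''-f'^2-2f'W_Y,\\
\tilde K(X,Y)&=\bar K(X,Y)-(1-\re^{-2f})K_{\gamma_r}(X,Y)
-f'^2-f'(W_X+W_Y),\\
\widetilde{\rm Rm}(\tilde X,\tilde Y,\tilde Y,\partial_r)
&=\re^{-f}\,\overline{\rm Rm}(X,Y,Y,\partial_r).
\end{align*}
Every $2$-plane $\tilde P$ has a $\tilde g$-orthonormal basis of the form
$\cos\alpha\,\partial_r+\sin\alpha\,\tilde X$, $\tilde Y$. Let $\bar P$
be spanned by $\cos\alpha\,\partial_r+\sin\alpha\,X$ and $Y$. Since
$f,f',f''\ge0$, the three formulas imply
\begin{equation}\label{eq:Kest}
\tilde K(\tilde P)\le\bar K(\bar P)+C(1-\re^{-2f})-f'^2-2f'W_{\min},
\end{equation}
where $W_{\min}$ is the least eigenvalue of $W$ and $C$ does not depend
on~$\lambda$.

For $R\le r\le R+\delta$ we have $\bar K\le-1$, and $W_{\min}\ge1$ by
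Eq.~(\ref{eq:comp}). If $\lambda\ge C$ then
$C(1-\re^{-2f})\le2Cf\le2f'$, so $\tilde K\le-1$. For
$R+\delta\le r\le R+3\delta$, the quantities $\bar K$ and $W_{\min}$ are
bounded independently of $\lambda$, whereas $f'\ge\lambda G_0(\delta)$.
Hence Eq.~(\ref{eq:Kest}) again gives $\tilde K\le-1$ for large
$\lambda$. Fix such a $\lambda$.

For $R+2\delta\le r\le R+3\delta$ we now have
$\tilde g=\rd r^2+y(r)^2\gamma$, where $y=\re^f$ and $y'>0$. Define a
function $F$ on the corresponding interval $J$ of values of $y$ by
$y'^2=1+F(y)$. For metrics of this form the condition $K\le-1$ means
that $y'^2\ge1+y^2$ and $y''\ge y$, that is,
\begin{equation}\label{eq:F}
F(y)\ge y^2,\qquad F'(y)\ge2y.
\end{equation}
Choose $\kappa\ge\kappa_0$ with $\kappa^2y^2\ge F(y)$ on $J$. Let $\psi$
be a smooth nondecreasing function that passes from $0$ to $1$ in the
interior of $J$. Then $\tilde F:=(1-\psi)F+\psi\kappa^2y^2$ satisfies
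Eq.~(\ref{eq:F}) on $[\min J,\infty)$. Redefine $y(r)$ for
$r\ge R+2\delta$ as the solution of $y'=(1+\tilde F(y))^{1/2}$ with the
same initial value. This solution agrees with the old function near
$R+2\delta$, exists for all larger $r$, and eventually has the form
$\kappa^{-1}\sinh(\kappa(r-r_0))$.
\end{proof}

\section{Barrier functions}\label{sec4}

By a \emph{frame} at a point we shall mean a pair $(\nu,P)$, where $\nu$
is a unit tangent vector and $P$ is a $2$-plane orthogonal to $\nu$. A
frame is \emph{adapted} to a function $V$ if $\nabla V=|\nabla V|\,\nu$.
At a critical point of $V$ every frame is adapted.

\begin{definition}\label{def}
\normalfont
Let $j\ge1$ be an integer and let $U\subset S$ be open and nonempty. A
smooth function $V$ on $\RR^n$ is a \emph{$(j,U)$-barrier} for
$g\in\calG$, with radii $R_2>R_1\ge j$, if
\begin{itemize}
\item[(B1)] $V=(r/R_2)^2$ on $B_{R_1}$, and $V\le1$ on $B_{R_2}$;
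\item[(B2)] $V(R_2\,\xi)\le-R_2^{\,j}$ for all $\xi\in S\setminus U$;
\item[(B3)] for every adapted frame at a point of the shell
$R_1\le r\le R_2$,
\[
\tr_P\Hess V+j\min\{0,\Hess V(\nu,\nu)\}>j\,|\nabla V|.
\]
\end{itemize}
The set of metrics in $\calG$ that admit a $(j,U)$-barrier is denoted by
$\calO(j,U)$.
\end{definition}

\begin{proposition}\label{pr:dense}
The set $\calO(j,U)$ is open and dense in $\calG$.
\end{proposition}

\begin{proof}
Let $V$ be a barrier for $g$. Conditions (B1) and (B2) do not involve the
metric. If (B3) failed for $V$ along a sequence of metrics converging to
$g$, a subsequence of the offending frames would converge to a frame that
is adapted to $V$ for $g$ and violates (B3). Hence $\calO(j,U)$ is open.

To prove density, we take $g\in\calG$ and $R\ge j$, and construct a
metric in $\calO(j,U)$ that equals $g$ on $B_R$.

\smallskip
\emph{Step 1: the hyperbolic end.} Since $S\setminus U$ is a proper
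compact subset of $S$, some M\"obius transformation maps it into a
hemisphere. Let $\gamma$ be the pull-back of the standard metric by this
transformation. Apply Proposition \ref{pr:ext} with $\kappa_0=6j$, and
put
\[
\rho:=\kappa(r-r_0),\qquad\rho_1:=\kappa(R_1-r_0).
\]
By Eq.~(\ref{eq:end}), the region $\{r\ge R_1\}$ with the metric
$\kappa^2\tilde g$ is isometric to the region $\{\rho\ge\rho_1\}$ of
$\HH^n$. We identify the two regions. By the choice of $\gamma$, we can
choose the axis so that
\begin{equation}\label{eq:hemi}
s(x)\ge0\qquad\text{whenever }|x|\ge R_1\text{ and }x/|x|\notin U.
\end{equation}

Take $t_0:=\rho_1+1$ in Section \ref{sec2}, and fix the corresponding
$t_1$, $\varphi$, $c$, $w$, and $C_0$. Let $\tilde g^\lambda$ be the
metric equal to $\tilde g$ on $B_{R_1}$ and to $\kappa^{-2}g^\lambda$
outside $B_{R_1}$. Since $t\le\rho$, it agrees with $\tilde g$ up to the
sphere $\rho=\rho_1+1$. Thus $\tilde g^\lambda$ is smooth, and it has the
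form (\ref{eq:polar}).

In the rest of the proof, all frames, gradients, and Hessians on
$\{\rho\ge\rho_1\}$ refer to the rescaled metric $g^\lambda$. For a frame
$(\nu,P)$ set
\begin{equation}\label{eq:D}
\calD f:=\tr_P\Hess f+j\min\{0,\Hess f(\nu,\nu)\}
-\frac{j}{\kappa}\,|\nabla f|.
\end{equation}
Condition (B3) for $\tilde g^\lambda$ is then equivalent to $\calD V>0$.
For a fixed frame, $\calD$ is positively homogeneous and superadditive:
$\calD(f_1+f_2)\ge\calD f_1+\calD f_2$.

\smallskip
\emph{Step 2: two estimates.} Fix any $\rho_*$, and let $\lambda$ be so
large that Propositions \ref{pr:curv} and \ref{pr:w}(b) apply. The
following estimates hold on $\{\rho_1\le\rho\le\rho_*\}$ for \emph{all}
frames, adapted or not.

Put $\ell:=\kappa r=\rho+\kappa r_0>0$. Then
$\Hess\ell^2=2\,\rd\rho^2+2\ell\Hess\rho$ and $|\nabla\ell^2|=2\ell$.
Every $2$-plane contains a unit vector orthogonal to $\nabla\rho$. So
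Eq.~(\ref{eq:comp}), applied to $g^\lambda$ on $\HH^n$, shows that
$\Hess\ell^2\ge0$ and $\tr_P\Hess\ell^2\ge2\ell$. As $j/\kappa\le1/6$, we
get
\begin{equation}\label{eq:D1}
\calD(\ell^2)\ge\ell>0.
\end{equation}

Next, put $\eta:=\bigl(20(1+j)\,t_1\bigr)^{-1}$. The function
$-\re^{-\eta w}$ has gradient $\eta\re^{-\eta w}\nabla w$ and Hessian
$\eta\re^{-\eta w}(\Hess w-\eta\,\rd w^2)$. On the tube $\{t\le t_1\}$ we
have $m\le t_1$, and Eq.~(\ref{eq:tube}) gives
\begin{equation}\label{eq:D2}
\calD(-\re^{-\eta w})\ge\eta\re^{-\eta w}
\Bigl(m-9(1+j)\,\eta\,m^2-\frac m2\Bigr)>0\qquad(t\le t_1).
\end{equation}

\smallskip
\emph{Step 3: the function $V$.} Let $\chi=\chi(\rho)$ be smooth, with
$0\le\chi\le1$, \,$\chi=0$ for $\rho\le\rho_1$, and $\chi=1$ for
$\rho\ge\rho_1+1$. Define
\begin{equation}\label{eq:V}
V_0:=A\,\ell^2-\chi\,\re^{-\eta w},\qquad
V:=\frac{V_0}{A\kappa^2R_2^2},
\end{equation}
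where the term containing $\chi$ is taken to be zero on $B_{R_1}$. The
constants $A$ and $R_2$ are chosen as follows.

On the compact shell $\rho_1\le\rho\le\rho_1+1$ the metric $g^\lambda$ is
hyperbolic for every $\lambda$. By Eq.~(\ref{eq:D1}) we can therefore fix
$A>0$, independent of $\lambda$, such that $\calD V_0>0$ on this shell
for all frames.

Condition (B1) holds for any $R_2>R_1$. Write $\rho_2:=\kappa(R_2-r_0)$.
If $\rho_2>\rho_1+1$ and $\xi\notin U$, then Eqs.\ (\ref{eq:wdecay}) and
(\ref{eq:hemi}) give
\[
V(R_2\,\xi)\le1-
\frac{\exp\bigl(\eta c\kappa(R_2-r_0)-\eta C_0\bigr)}{A\kappa^2R_2^2}.
\]
The right-hand side is less than $-R_2^{\,j}$ for large $R_2$. Fix such
an $R_2$, so that (B2) holds. Note that $V$ and $R_2$ have been chosen
independently of~$\lambda$.

\smallskip
\emph{Step 4: the choice of $\lambda$.} Take $\rho_*:=\rho_2+1$, and let
$\lambda$ be at least as large as Step~2 requires. We have $\calD V_0>0$
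for $\rho_1\le\rho\le\rho_1+1$ by the choice of $A$. On the set
$\{t\le t_1,\ \rho_1+1\le\rho\le\rho_2\}$, the same follows from Eqs.\
(\ref{eq:D1}) and (\ref{eq:D2}) by superadditivity.

It remains to consider the compact set $E:=\{t\ge t_1,\ \rho\le\rho_2\}$.
There $\chi=1$, the function $V_0$ depends only on $(t,s)$, and by
Proposition~\ref{pr:w}(a)
\[
\langle\nabla V_0,\nabla\varphi\rangle
=2A\ell\,\langle\nabla\rho,\nabla\varphi\rangle
+\eta\re^{-\eta w}\langle\nabla w,\nabla\varphi\rangle>0.
\]
Moreover $\min_E\varphi>0$, so $G_\lambda(\varphi)\to\infty$ uniformly on
$E$ as $\lambda\to\infty$. From Eqs.\ (\ref{eq:G}) and (\ref{eq:mu}) we
conclude that
\begin{equation}\label{eq:muinf}
\mu_\lambda(V_0)\to+\infty\quad\text{uniformly on }E.
\end{equation}
On the other hand, $|\nabla V_0|$ and the norm of $\Hess_BV_0$ are
bounded on $E$ by a constant $C_1$ independent of $\lambda$.

Since $\nabla V_0\ne0$ on $E$, the vector $\nu$ of an adapted frame is
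tangent to the base. The restriction of $\Hess V_0$ to $\nu^\perp$ thus
has one eigenvalue in $[-C_1,C_1]$, and its other $n-2$ eigenvalues equal
$\mu_\lambda(V_0)$. Hence, for all adapted frames and all large
$\lambda$,
\[
\calD V_0\ge\mu_\lambda(V_0)-(j+2)\,C_1>0\qquad\text{on }E.
\]

Fix such a $\lambda$. Then $V$ satisfies (B1)--(B3) for
$\tilde g^\lambda$. By Proposition \ref{pr:curv} and because
$\kappa\ge1$, this metric has $K\le-1$ in a neighborhood of $B_{R_2}$. A
second application of Proposition \ref{pr:ext} gives a metric in $\calG$
that agrees with $\tilde g^\lambda$ on $B_{R_2}$. It belongs to
$\calO(j,U)$ and equals $g$ on $B_R$.
\end{proof}

We shall use condition (B3) through the following two consequences.

\begin{proposition}\label{pr:ineq}
Let $V$ be a $(j,U)$-barrier for $g\in\calG$.

{\rm(a)} At a point of the shell $R_1\le r\le R_2$, every $k$-plane
$\Pi$ orthogonal to $\nabla V$, with $2\le k\le n-1$, satisfies
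$\tr_\Pi\Hess V>j\,|\nabla V|$.

{\rm(b)} At a point of $B_{R_2}$, let $\nu$ be a unit vector with
$\nabla V=|\nabla V|\,\nu$. Then
\begin{equation}\label{eq:sub}
\tr_{\nu^\perp}\Hess V+b\,\Hess V(\nu,\nu)>|\nabla V|
\qquad(0\le b\le j).
\end{equation}
\end{proposition}

\begin{proof}
At a point of the shell, let $\nabla V=|\nabla V|\,\nu$, and let
$\sigma_1\le\dots\le\sigma_{n-1}$ be the eigenvalues of $\Hess V$ on
$\nu^\perp$. Condition (B3) says that
\[
\sigma_1+\sigma_2+j\min\{0,\Hess V(\nu,\nu)\}>j\,|\nabla V|.
\]
In particular $\sigma_2>0$, so the trace over any subspace of $\nu^\perp$
of dimension at least $2$ is at least $\sigma_1+\sigma_2$. This proves
(a), where at a critical point we choose $\nu\perp\Pi$. It also proves
(b) on the shell.

On $B_{R_1}$ the function $V$ is a positive multiple of $r^2$. By
Eq.~(\ref{eq:comp}), $\Hess r^2$ is positive definite, and for $r>0$ we
have $\tr_{\nu^\perp}\Hess r^2\ge4r\coth r>|\nabla r^2|$. This gives (b)
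on $B_{R_1}$.
\end{proof}

\section{Proof of the main results}\label{sec5}

Let $\calU$ be a countable base of nonempty open subsets of $S$, and
define
\[
\calG_*:=\bigcap_{j\ge1}\ \bigcap_{U\in\calU}\calO(j,U).
\]
By Proposition \ref{pr:dense} and Baire's theorem, $\calG_*$ is a dense
$G_\delta$ subset of $\calG$. From now on we fix $g\in\calG_*$.

Recall (see Ref.\ \cite{Sim}) that a \emph{$k$-varifold} is a Radon
measure $\Theta$ on the bundle of tangent $k$-planes $(x,\Pi)$. Its
\emph{support} is the support of its projection to the manifold. We say
that $\Theta$ has \emph{mean curvature at most $H$} in an open set if
\begin{equation}\label{eq:var}
\int\dv_\Pi X\,\rd\Theta\le H\int|X|\,\rd\Theta
\end{equation}
for all smooth vector fields $X$ with compact support in that set. It is
\emph{stationary} if this holds in the whole manifold with $H=0$. The
test field in the next proof is the usual one in maximum principles for
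varifolds (cf.\ White \cite{Wh}).

\begin{theorem}[cf.\ Theorem \ref{th1}]\label{th3}
Let $2\le k\le n-1$, and let $\Theta$ be a $k$-varifold with mean
curvature at most $H$ outside some ball $B_R$. If its support $\Sigma$
meets every sufficiently large sphere centered at the origin, then
$\partial_\infty\Sigma=S$.
\end{theorem}

\begin{proof}
Suppose that $\partial_\infty\Sigma\ne S$. Then we can choose
$U\in\calU$ and an integer $j>\max\{H,R\}$ with two properties: $\Sigma$
contains no point $x$ with $|x|\ge j$ and $x/|x|\in U$, and $\Sigma$
meets every sphere of radius at least $j$. Let $V$ be a $(j,U)$-barrier.

Let $v$ be the maximum of $V$ on $\Sigma\cap B_{R_2}$, and let $Z$ be the
compact set where it is attained. Since $\Sigma$ meets the sphere
$r=R_1$, we have $v\ge(R_1/R_2)^2$. By (B1) and (B2), it follows that
\[
Z\subset\{R_1\le r<R_2\}.
\]

Write $\nabla_\Pi V$ for the projection of $\nabla V$ onto a $k$-plane
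$\Pi$. By Proposition \ref{pr:ineq}(a), the quantity
$\tr_\Pi\Hess V-H|\nabla V|$ is positive on those planes over $Z$ for
which $\nabla_\Pi V=0$. By compactness there are a number $\Lambda>0$ and
an open neighborhood $\Omega\subset\{R<r<R_2\}$ of $Z$ such that
\begin{equation}\label{eq:Lambda}
\tr_\Pi\Hess V+\Lambda\,|\nabla_\Pi V|^2>H\,|\nabla V|
\end{equation}
for all $k$-planes over $\Omega$.

Choose $v_0<v$ so close to $v$ that the compact set
$Z_0:=\Sigma\cap B_{R_2}\cap\{V\ge v_0\}$ lies in $\Omega$. Let
$\zeta\ge0$ be a smooth function with compact support in $\Omega$ that
equals $1$ near $Z_0$, and put
\[
X:=\zeta\,G_\Lambda(V-v_0)\,\nabla V.
\]
On $\Sigma$ we have $G_\Lambda(V-v_0)\,\nabla\zeta=0$. Therefore, by
Eqs.\ (\ref{eq:G}) and (\ref{eq:Lambda}),
\[
\dv_\Pi X\ge\zeta\,G_\Lambda(V-v_0)
\bigl(\tr_\Pi\Hess V+\Lambda|\nabla_\Pi V|^2\bigr)\ge H|X|
\]
at all points of $\Sigma$. The last inequality is strict in a
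neighborhood of $Z$, and this neighborhood has positive mass because
$\emptyset\ne Z\subset\Sigma$. Integration now contradicts
Eq.~(\ref{eq:var}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
In case (ii), the immersion defines a varifold, which by the divergence
theorem has bounded mean curvature away from the boundary. Its support is
connected and unbounded, so it meets all large spheres, and Theorem
\ref{th3} applies.

In case (i), suppose that $\Sigma$ meets $B_R$ but not $\partial B_R$.
Let $\zeta$ be a smooth function, supported in the interior of $B_R$,
that equals $1$ near $\Sigma\cap B_R$. By Eq.~(\ref{eq:comp}), the field
$X=\zeta\,\nabla r^2$ satisfies $\dv_\Pi X\ge2k$ on $\Sigma\cap B_R$, and
it vanishes near the rest of $\Sigma$. This contradicts stationarity.
Hence $\Sigma$ meets all large spheres, and Theorem \ref{th3} applies
again.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
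Fix $\xi\in S$ and a real number $u_0>\limsup_{x\to\xi}u(x)$; if there is
no such number, then Eq.~(\ref{eq:limsup}) is trivial. It suffices to
prove that $u\le u_0$ everywhere. There is $U\in\calU$ such that, for all
large $j$,
\begin{equation}\label{eq:u0}
u(x)\le u_0\qquad\text{whenever }|x|\ge j\text{ and }x/|x|\in U.
\end{equation}
For each such $j$, let $V$ be a $(j,U)$-barrier.

\smallskip
\emph{Case} (i). Take $j\ge L$, and set $y:=u_0+(1-V)/j$. We first show
that $\calQ y\le0$ weakly in the interior of $B_{R_2}$. To allow for
critical points of $V$, put $z:=(|\nabla y|^2+\varepsilon^2)^{1/2}$ with
$\varepsilon>0$. The field $a(z)z^{-1}\nabla y$ is of class $C^1$, and
\[
\dv\left(\frac{a(z)}{z}\,\nabla y\right)
=-\frac{a(z)}{jz}\,
\bigl(\tr_{\nu^\perp}\Hess V+b\,\Hess V(\nu,\nu)\bigr),
\]
where $\nu$ is as in Proposition \ref{pr:ineq}(b) and
\[
b=\frac{\varepsilon^2}{z^2}
+\frac{|\nabla y|^2}{z^2}\cdot\frac{z\,a'(z)}{a(z)}\in[0,L].
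\]
By Eq.~(\ref{eq:sub}) this divergence is negative. As $\varepsilon\to0$,
the field converges uniformly to $a(|\nabla y|)\nabla y/|\nabla y|$,
understood as zero at critical points. This proves the claim.

Next we check that $u\le y$ on $\partial B_{R_2}$. In the directions of
$U$ this follows from Eq.~(\ref{eq:u0}) and (B1). In the other
directions, (B2) and the inequality $R_2\ge j$ give
\[
y\ge u_0+R_2^{\,j-1}\ge C(1+R_2)^N\ge u,
\]
provided that $j$ is large enough.

The map $\theta\mapsto a(|\theta|)\,\theta/|\theta|$ is strictly monotone
on each tangent space. Testing the inequalities $\calQ u\ge0\ge\calQ y$
with $(u-y-\delta)^+$, where $\delta>0$, therefore shows that $u\le y$ on
$B_{R_2}$. Since $V\ge0$ on $B_j$, we obtain $u\le u_0+1/j$ on $B_j$. Now
let $j\to\infty$.

\smallskip
\emph{Case} (ii). On the set $D:=B_{R_2}\cap\{V>-j\}$ consider
\[
y:=u_0+\ln\frac{1+j}{V+j}.
\]
Then $\nabla y=-\nabla V/(V+j)$ and
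$\Hess y=-(V+j)^{-1}\Hess V+\rd y^2$. Let $\calQ$ be the minimal graph
operator and put $b:=(1+|\nabla y|^2)^{-1}$. By Eq.~(\ref{eq:sub}),
\begin{align*}
\sqrt{1+|\nabla y|^2}\;\calQ y
&=\tr_{\nu^\perp}\Hess y+b\,\Hess y(\nu,\nu)\\
&<-|\nabla y|+\frac{|\nabla y|^2}{1+|\nabla y|^2}\le0.
\end{align*}

Since $y\to+\infty$ as $V\downarrow-j$, the function $u-y$ attains its
maximum on $D$. At a maximum point with $r<R_2$ we would have
$\nabla u=\nabla y$ and $\Hess u\le\Hess y$, whence
$\calQ u\le\calQ y<0$, which is impossible. So the maximum is attained on
$D\cap\partial B_{R_2}$. By (B2) the direction of such a point lies in
$U$, and there $u\le u_0\le y$. Thus $u\le y$ on $D$. In particular
$u\le u_0+\ln(1+1/j)$ on $B_j$, and again we let $j\to\infty$.

\smallskip
The last assertion of the theorem follows by applying
Eq.~(\ref{eq:limsup}) to both $u$ and~$-u$.
\end{proof}

\begin{proof}[Proof of the Corollary]
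Let $X_t$ be Brownian motion started at $x$, and let $U\in\calU$. For
each integer $j>|x|$ take a $(j,U)$-barrier $V$. Let $T_j$ be the exit
time from the corresponding ball $B_{R_2}$, and let $A_j$ be the event
that the direction of $X_{T_j}$ lies in $U$.

Eq.~(\ref{eq:sub}) with $b=1$ shows that $\Delta V>0$ on $B_{R_2}$, so
$V(X_{t\wedge T_j})$ is a bounded submartingale. The optional stopping
theorem, together with (B1) and (B2), gives
\[
0\le V(x)\le\EE_x\bigl[V(X_{T_j})\bigr]
\le1-j\,\bigl(1-\PP_x(A_j)\bigr).
\]
Hence $\PP_x(A_j)\to1$, and almost surely infinitely many of the events
$A_j$ occur. As $|X_{T_j}|\ge j$, the path then accumulates at a point of
the closure of $U$. With probability~$1$ this holds for all $U\in\calU$
simultaneously. The set of accumulation points in $S$ is thus dense, and
since it is closed, it equals~$S$.
\end{proof}

\end{document}
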